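\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{invlemma}{Invariance lemma}
\newtheorem*{complemma}{Compression lemma}
\newtheorem*{strlemma}{Straightening lemma}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Embt}{\mathrm{Emb}^{\mathrm{top}}}
\newcommand{\Immt}{\mathrm{Imm}^{\mathrm{top}}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}

\title{Smoothing families of embeddings in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small
\textbf{Abstract}\quad We prove that smoothing theory holds for spaces of embeddings in a 4-manifold when the source has handles of index at most one, or is a surface with a dual sphere in the boundary. This supplies the missing dimension in results of Burghelea and Lashof \cite{BL,La}, and shows that topological embedding calculus converges in dimension four. There is also an equivariant version.

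\textbf{AMS Classification}\quad 57R10, 57R40, 57K40; 57N35, 55R80, 57S17

\textbf{Keywords}\quad Smoothing theory, 4-manifolds, spaces of embeddings, configuration spaces, compression, embedding calculus
}

\bigskip

Our subject is the difference between the spaces of smooth and of topological embeddings in a 4-manifold. In dimensions five and above this difference is the same as that between smooth and topological immersions, and is therefore a matter of bundle theory \cite{BL,KS,La}. Dimension four is excluded from this theorem. It is consequently missing from such applications as the convergence of topological embedding calculus \cite{KrK} and the delooping of spaces of long knots by topological Stiefel manifolds \cite{ST}. For 2-handles the four-dimensional statement is false. For 1-handles, and so for knots and graphs, it has to our knowledge remained open. We prove it here, for every smooth 4-manifold with compact boundary and for families with any number of parameters.

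The closest earlier results are these. Quinn \cite{Qu} smooths a single handle of index 0 or 1. Cha and Kim \cite{CK1,CK2} smooth single surfaces and single isotopies in the presence of a dual sphere. Arone and Szymik \cite{AS} and Knudsen and Kupers \cite{KnK} compare the spaces of \emph{smooth} knots for different smooth structures on a 4-manifold, and our invariance lemma rests on their use of configuration spaces.

The plan of the proof resembles that of Rourke and Sanderson \cite{RS}. They compare two spaces by describing the homotopy classes of both as families of one kind, those of the smaller space being the \emph{parallel} ones. A general family is then made parallel by shrinking it towards a spine and working patch by patch, one isotropy type at a time. We work with families of smooth structures in place of families of framings.

In all that follows $M$ is a smooth 4-manifold whose boundary $Y$ is compact, possibly empty, and has a fixed collar.

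\section{Notation and results}

A \emph{handlebody on $Y$} is a compact smooth 4-manifold $P$ formed from $Y\times I$ by attaching handles of index at most 3 away from $Y=Y\times 0$. The rest of its boundary is denoted $\partial_1P$. If only the indices 0 and 1 occur then $P$ is a \emph{1-handlebody}. We call $P$ \emph{thin} if there is a 1-handlebody $A$ on some closed 3-manifold $Y'$, with $\partial_1A=Y$, such that $A\cup_YP$ also has the structure of a 1-handlebody on $Y'$. Every 1-handlebody is thin (take $A$ to be a collar). Thin handlebodies with 2-handles arise in theorem 2.

Put $N=P\cup\partial_1P\times[0,\infty)$. The \emph{height} of a point of $N$ is its coordinate in $[0,\infty)$, taken to be zero on $P$, and $N_r$ is the set of points of height less than $r$.

Let $X$ be a smooth manifold, possibly with corners. A \emph{family of topological immersions} of $N$ in $M$ over $X$ is a local homeomorphism $g\colon X\times N\to X\times M$ which commutes with projection on $X$ and which, near $X\times Y$, is the identification of collars. We write $g_x\colon N\to M$ for its members. It is a family of \emph{embeddings} if it is injective, and it is \emph{smooth} if it is a local diffeomorphism. The families over simplices define spaces $\Immt(N,M)$ and $\Embt(N,M)$, and the smooth families define subspaces $\Imm(N,M)$ and $\Emb(N,M)$. Homotopy classes are represented by families over discs. Families which are to be glued along a face of the parameter space are first made constant in the normal direction, and we shall not mention this again.

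\begin{theorem}
If $P$ is thin then the square
\[
\begin{array}{ccc}
\Emb(N,M)&\longrightarrow&\Embt(N,M)\\
\downarrow&&\downarrow\\
\Imm(N,M)&\longrightarrow&\Immt(N,M)
\end{array}
\]
is homotopy cartesian.
\end{theorem}

The bottom row is known. By the immersion theorems of Smale and Hirsch and of Lees \cite{Le}, its terms are weakly equivalent to the spaces of vector bundle maps and of microbundle maps $TN\to TM$ which are standard near $Y$. Let $\Gamma(P)$ be the space of lifts to $BO(4)$, fixed on $Y$, of the map $P\to B\Top(4)$ classifying the tangent microbundle. It is based at the lift given by the smooth structure, and it is a space of sections of a bundle with fibre $\Top(4)/O(4)$. Recall from \cite[8.7A]{FQ} that this fibre is 2-connected, with $\pi_3=\Z/2$ and $\pi_4=0$.

\begin{corollary}
If $P$ is thin then there is a homotopy fibre sequence
\[
\Emb(N,M)\to\Embt(N,M)\to\Gamma(P).
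\]
\end{corollary}

\begin{proof}
A microbundle map $TN\to TM$ pulls back the vector bundle structure of $TM$ to a point of $\Gamma(P)$. A path from this point to the basepoint amounts to a deformation to a vector bundle map. Thus $\Imm(N,M)$ is the homotopy fibre of a map $\Immt(N,M)\to\Gamma(P)$. Now apply theorem 1.
\end{proof}

Next let $L$ be a compact smooth manifold of dimension 1 or 2, with a given smooth embedding $\partial L\subset Y$. Immersions of $L$ in $M$ are to take interior to interior and to be the product of this embedding with the collar near $\partial L$. A family of them is \emph{locally flat} if, locally in the parameter, it is the restriction of a family of topological immersions of a 4-manifold with boundary $Y$ which contains $L$ as a locally flat submanifold. By the isotopy extension theorem \cite{EK,Si} this agrees with the usual local definition. Such families define $\Immt(L,M)$ and $\Embt(L,M)$. When $L$ is a surface, a \emph{boundary dual} for $L$ is a smooth 2-sphere in $Y$ which meets $\partial L$ transversely in exactly one point.

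\begin{theorem}
Let $L$ be a compact 1-manifold, or a compact connected surface with a boundary dual. Then the square of theorem 1, with $L$ in place of $N$, is homotopy cartesian.
\end{theorem}

Let $\K=\Emb(I,D^4)$ be the space of smooth long knots. It is simply connected and $\pi_2\K=\Z$, see \cite{Bu}. Let $V=\Top(4)/\Top(4,1)$, where $\Top(4,1)$ is the subgroup which fixes a line pointwise.

\begin{corollary}
{\rm(a)} For every $M$, the homotopy fibre of $\Emb(I,M)\to\Embt(I,M)$ over a smooth arc is weakly equivalent to $\K$.

{\rm(b)} The homotopy fibre of $\K\to\Imm(I,D^4)$ over the straight arc is weakly equivalent to $\Omega^2V$.
\end{corollary}

\begin{proof}
By theorem 2 the fibre in (a) is that of $\Imm(I,M)\to\Immt(I,M)$. By immersion theory \cite{La,Le} this is the loop space of the homotopy fibre of $O(4)/O(3)\to V$, whatever $M$ may be. So we may take $M=D^4$. Isotopy extension exhibits the component of the straight arc in $\Embt(I,D^4)$ as the quotient of $\Homeo_\partial(D^4)$ by the subgroup fixing the arc. The Alexander trick contracts both groups, so this component is contractible. It contains all the smooth arcs because $\K$ is connected, and (a) follows.

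By theorem 2 again, the fibre in (b) maps by a weak equivalence to the fibre of $\Embt(I,D^4)\to\Immt(I,D^4)\simeq\Omega V$. The latter therefore lies over the contractible component, and so is $\Omega^2V$.
\end{proof}

Thus local knots account for the whole difference between smooth and topological arcs. Part (b) is the topological delooping of \cite{La,ST} for long knots in the dimension omitted there.

Let $\OO_k$ be the poset of open subsets of $N$ which are disjoint unions of a smooth open collar of $Y$ and at most $k$ smooth open balls. For a contravariant functor $E$ on the open subsets containing $Y$, the $k$th stage of the Taylor tower of \cite{We} is $T_kE(N)=\operatorname{holim}_{U\in\OO_k}E(U)$.

\begin{theorem}
If $P$ is a 1-handlebody then $\Embt(N,M)\to T_k\Embt(N,M)$ is $k$-connected for each $k\ge1$. In particular the tower converges.
\end{theorem}

Finally let a finite group $G$ act smoothly on $M$, preserving the collar. A \emph{$G$-handle of type $(m,j)$} is a manifold $G\times_H(D^j\times D^{m-j}\times D(W))$. Here $W$ is an orthogonal representation of the subgroup $H$ with $W^H=0$ and $m+\dim W=4$, and $H$ acts trivially on the first two factors. The handle is attached along the part where the first coordinate lies in $\partial D^j$.

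\begin{theorem}
Let $P$ be built from $Y\times I$ by attaching $G$-handles, and suppose that $j\le1$ for every handle with $m=4$. Then the square of theorem 1, formed from equivariant families, is homotopy cartesian.
\end{theorem}

If $G$ acts effectively and $M$ is compact and connected, then a regular neighbourhood of the union of $Y$ and the singular set is an example, since only handles with $m\le3$ occur. The isotopy classification of equivariant smoothings due to Lashof and Rothenberg \cite{LR} excludes four-dimensional strata.

\textbf{Remarks\quad 1}\quad Theorem 1 fails for a general 2-handle. Take $M=D^4$ and attach a 0-framed 2-handle to $S^3\times I$ along a knot which is topologically but not smoothly slice, see \cite{Go}. Then $\Embt(N,M)$ is non-empty and $\Gamma(P)$ is connected, but $\Emb(N,M)$ is empty. So the sequence of corollary 1 is not a fibre sequence.

\textbf{2}\quad Corollary 1 can be used to calculate with homeomorphism groups. Let $P\subset D^4$ be a collar together with one 1-handle, so that the complement is $S^2\times D^2$. By isotopy extension and the Alexander trick, $\Homeo_\partial(S^2\times D^2)\simeq\Omega\Embt(N,D^4)$. The space $\Emb(N,D^4)$ of framed long knots fibres over $\K$ with fibre $\Omega SO(3)$. The group $\pi_2$ of this fibre injects, as we see by mapping to $\Omega SO(4)$ by the derivative. So the total space has $\pi_1=0$ and $\pi_2=\Z^2$. Since $\Gamma(P)\simeq\Omega(\Top(4)/O(4))$, we obtain an exact sequence
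\[
0\to\Z^2\to\pi_1\Homeo_\partial(S^2\times D^2)\to\Z/2\to0.
\]

\section{Proof of theorem 1}

In outline the argument is as follows. A point of the homotopy pull-back is a path of topological immersions which starts at a smooth immersion and ends at an embedding. It induces a path of smooth structures on $N$, and it consists of smooth maps precisely when this path is parallel. We make the path parallel by carrying a copy of $P$ along it with a flow. The flow may take $P$ out towards the end of $N$, so at regular intervals we stop and compress $P$ back towards the spine. We cannot do this by sliding down the collar, which need not be smooth in the induced structure. However sliding does deform the configuration spaces of $N$, and these control the smooth embeddings of a thin handlebody. We begin with this last point.

For a smooth 4-manifold $Q$ with boundary $Y$, let $\Emb(P,Q)$ be the space of smooth embeddings which are standard near $Y$. An inclusion $Q'\subset Q$ of an open neighbourhood of $Y$ is a \emph{topological isotopy equivalence} if there is a topological embedding $Q\to Q'$ such that both composites are isotopic through topological embeddings to the identity, everything being fixed near $Y$. For example $N_r\subset N_s$ is one whenever $0<r<s$.

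\begin{invlemma}
If $P$ is thin and $Q'\subset Q$ is a topological isotopy equivalence, then $\Emb(P,Q')\to\Emb(P,Q)$ is a weak equivalence.
\end{invlemma}

\begin{proof}
Suppose first that $P$ is a 1-handlebody. We use the convergence theorem of Goodwillie, Klein and Weiss, see \cite[sections 2 and 5]{GW} and \cite{GK}. This states that, for smooth embeddings in an $n$-manifold of a manifold built from a collar with handles of index at most $q\le n-3$, the map to the $k$th stage of the Taylor tower is $(k(n-q-2)-q+1)$-connected. Hence
\begin{equation}\label{conv}
\Emb(P,Q)\simeq\Emb(N,Q)\longrightarrow T_k\Emb(N,Q)
\end{equation}
is $k$-connected, and likewise for $Q'$. It is therefore enough to show that $\Emb(U,Q')\to\Emb(U,Q)$ is a weak equivalence for all $k$ and all $U\in\OO_k$.

Suppose that $U$ has $j$ balls, and let $F_j(Q)$ be the space of ordered configurations of $j$ points in the interior of $Q$. Taking derivatives at the centres of the balls gives a weak equivalence from $\Emb(U,Q)$ to the bundle over $F_j(Q)$ whose fibre consists of a tangent frame at each of the points. The corresponding space for $Q'$ is the restriction of this bundle to $F_j(Q')$. Topological embeddings and isotopies act on configuration spaces, so $F_j(Q')\subset F_j(Q)$ is a homotopy equivalence. This completes the first case. (The convergence theorem, and so this argument, applies equally to a handle attached along a compact part of the boundary of $Q$. We shall use this in section 4.)

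For a general thin $P$ we use the device behind the light bulb theorem of Kosanovi\'c and Teichner \cite{KT}. Choose $A$ as in the definition of thin. By smooth isotopy extension the restriction
\[
\Emb(A\cup P,\,A\cup Q)\longrightarrow\Emb(A,\,A\cup Q)
\]
is a fibration, and its fibre over the inclusion is weakly equivalent to $\Emb(P,Q)$. The same holds for $Q'$. Now $A$ and $A\cup P$ are 1-handlebodies and $A\cup Q'\subset A\cup Q$ is a topological isotopy equivalence. By the first case we have weak equivalences of bases and of total spaces, and hence of fibres.
\end{proof}

A \emph{smoothing of $N$ over $X$} is a smooth structure $e$ on $X\times N$ for which projection on $X$ is a submersion, and which is the product structure near $X\times Y$. (These are the sliced families of \cite[Essay V]{KS}.) We say that $e$ is \emph{parallel} if it is the product structure everywhere. A family $g$ of topological immersions pulls back the structure of $X\times M$ to a smoothing, and this is parallel if and only if $g$ is smooth.

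By a \emph{smooth family of embeddings of $P$ in $e$} we mean a map $X\times P\to X\times N$ over $X$ which is a smooth embedding from the product structure to $e$, and is the identity near $X\times Y$.

\begin{complemma}
Let $P$ be thin and let $e$ be a smoothing of $N$ over a compact manifold $X$. Any smooth family of embeddings of $P$ in $e$ with images in $N_3$ is smoothly isotopic, through such families, to one with images in $N_2$.
\end{complemma}

The intermediate families are not required to stay in $N_3$.

\begin{proof}
Let $n=\dim X$ and $\eta=1/(2n+2)$. Consider a point $x_0\in X$, and write $Q_r$ for $N_r$ with the smooth structure of the fibre of $e$ over $x_0$. Lift the coordinate vector fields of a chart at $x_0$ to vector fields which are smooth for $e$ and are the product fields near $X\times Y$. Their flows give a neighbourhood $O$ of $x_0$ and an open embedding $h\colon O\times Q_5\to O\times N$ over $O$ which is smooth for $e$, is the identity near $O\times Y$, and is the inclusion over $x_0$. The closure of $N_5$ is compact. So by taking $O$ small we can arrange that each $h_x$ alters heights by less than $\eta$ and has image containing $N_4$.

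Triangulate $X$ so finely that every simplex lies in a patch $O$ of this kind. We construct the isotopy by induction over the skeleta, as a family which is continuous in the $C^\infty$ topology. Over the $j$-skeleton we require that it stay in $N_{3+(2j+2)\eta}$ and that it end in $N_{1+(2j+2)\eta}$.

Let $\sigma$ be a $j$-simplex lying in the patch $O$. The isotopy is already given on the $j$-disc $\sigma\times0\cup\partial\sigma\times I$, whose boundary is $\partial\sigma\times1$. Composing with the maps $h_x^{-1}$ turns it into a map from this disc and its boundary to the pair
\[
\bigl(\Emb(P,Q_{3+(2j+1)\eta}),\ \Emb(P,Q_{1+(2j+1)\eta})\bigr).
\]
By the invariance lemma the inclusion of the second space in the first is a weak equivalence. So the map extends over $\sigma\times I$, with $\sigma\times1$ going to the second space. Composing with the maps $h_x$ gives the required isotopy over $\sigma$.

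After the step $j=n$ the isotopy is defined over $X$ and ends in $N_2$. Both this condition and that of being an embedding are open, so we can approximate by a smooth isotopy with the same initial family.
\end{proof}

The next proof alternates short steps with compressions, in the manner of the covering homotopy arguments of Smale and Gromov, cf.\ \cite[2.2]{Gr}.

\begin{strlemma}
Let $P$ be thin, let $X$ be a compact manifold, and let $e$ be a smoothing of $N$ over $X\times I$ which is parallel over $X\times0$. Then there are a smooth non-decreasing surjection $\lambda\colon I\to I$ and a family $\beta$ of topological embeddings of $N$ in $N$ over $X\times I$, with each $\beta_{x,0}$ the identity, such that $\beta^*\lambda^*e$ is parallel.
\end{strlemma}

Here $\lambda^*e$ is the smoothing whose fibre over $(x,t)$ is that of $e$ over $(x,\lambda(t))$.

\begin{proof}
Choose a vector field on $X\times I\times N$ which is smooth for $e$, projects to $\partial/\partial t$ on $X\times I$, and is the product field near $X\times I\times Y$. By compactness there is an integer $l$ such that every flow line starting at height at most 2 can be continued for time $1/l$, or until it reaches $t=1$, without leaving $N_3$.

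Begin at $t=0$ with the constant family given by the inclusion $P\subset N_2$. This is a smooth family of embeddings in $e$, because $e$ is parallel there. Flow for time $1/l$. The result is a smooth family of embeddings of $P$ in the restriction of $e$ to $X\times\{1/l\}$, with images in $N_3$. Now hold $t$ fixed, and use the compression lemma to move this family into $N_2$. Flow again for time $1/l$, and so on. The length of the step does not depend on the family being carried, so we reach $t=1$ after $l$ steps.

Let $\lambda$ record the value of $t$ during this process, slowing down to be stationary at the pauses. We have constructed a smooth family of embeddings of $P$ in $\lambda^*e$ which starts with the inclusion. To replace $P$ by $N$, choose a smooth isotopy of embeddings $c_s\colon N\to N$, fixed near $Y$, with $c_0$ the identity and $c_1(N)\subset P$. Run this isotopy during an extra pause at $t=0$, and from then on compose the embeddings of $P$ with $c_1$. The resulting family $\beta$ is a smooth open embedding from the product structure to $\lambda^*e$, as required.
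\end{proof}

We can now prove theorem 1. Let $Z$ be the homotopy pull-back of the square. A family in $Z$ over $X$ is a family of topological immersions over $X\times I$ which is smooth over $X\times0$ and consists of embeddings over $X\times1$. Let $Z'$ be the subspace defined by those families which are smooth over all of $X\times I$. Contracting paths to their final points shows that the constant paths give a homotopy equivalence $\Emb(N,M)\to Z'$. So it suffices to show that any map $(D^k,\partial D^k)\to(Z,Z')$, $k\ge0$, can be deformed as a map of pairs into $Z'$.

Such a map is represented by a family $g$ over $D^k\times I$ which satisfies:
\begin{itemize}
\item[(i)] $g$ is smooth over $J=D^k\times0\cup\partial D^k\times I$;
\item[(ii)] $g$ consists of embeddings over $D^k\times1$.
\end{itemize}
Apply the straightening lemma to the smoothing $e$ induced by $g$. The linear homotopy from the identity of $I$ to $\lambda$ preserves (i) and (ii). So we may replace $g_{x,t}$ by $g_{x,\lambda(t)}$, and assume that $\beta^*e$ is parallel. Define
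\begin{equation}\label{defo}
g^u_{x,t}=g_{x,t}\circ\beta_{x,ut},\qquad 0\le u\le1.
\end{equation}
Then $g^0=g$, and $g^1$ is smooth because it induces the parallel smoothing $\beta^*e$. Condition (ii) holds for all $u$, since a composite of embeddings is an embedding. Over $D^k\times0$ the deformation is constant. Over $\partial D^k\times I$ the smoothing $e$ is parallel, so there $\beta$ is smooth in the ordinary sense and hence so is (\ref{defo}). Thus (i) is preserved as well, and (\ref{defo}) is the required deformation.\qed

\section{Proofs of theorems 2 and 3}

\textbf{Proof of theorem 2}

We shall thicken $L$ to a handlebody and use the deformation just constructed. First we check that the handlebodies which arise are thin.

Let $\nu$ be a vector bundle over $L$ with fibre of dimension $4-\dim L$, identified over $\partial L$ with the normal bundle of $\partial L$ in $Y$. Let $P$ be the union of $Y\times I$ with the disc bundle of $\nu$, glued along a collar of $\partial L$. Each handle of $L$, relative to this collar, thickens to a handle of $P$ of the same index. So if $\dim L=1$ then $P$ is a 1-handlebody.

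Suppose that $L$ is a connected surface with boundary dual $S$. Cut $L$ into a disc along arcs whose ends avoid $S$. Then $P$ has some 1-handles, attached away from $S\times1$, and one 2-handle whose attaching circle crosses $S\times1$ exactly once. Let $A$ be the trace of surgery on $S\subset Y$, turned upside down. It has a single 1-handle, with belt sphere $S$, and in $A\cup P$ this handle is cancelled by the 2-handle. Only 1-handles remain, so $P$ is thin.

As in section 2, we are given a locally flat family $g$ of immersions of $L$ over $D^k\times I$ satisfying (i) and (ii), and we must deform it to a smooth family while preserving these conditions. Since $J$ is a disc, the normal bundles of the smooth immersions over $J$ can all be identified with one bundle $\nu$. Form $P$ and $N$ from $\nu$ as above.

By a \emph{thickening} of $g$ we mean an extension to a family of topological immersions of a 4-manifold containing $Y\cup L$, regarded as a germ along $Y\cup L$. The tubular neighbourhood theorem gives a smooth thickening $\tilde g$ over $J$, defined on a neighbourhood of $Y\cup L$ in $N$. By local flatness there is a thickening near every parameter value. Any two thickenings differ by a unique family of germs of homeomorphisms fixing $Y\cup L$, so the thickenings are the local trivialisations of a bundle of germs over $D^k\times I$. Now $(D^k\times I,J)$ is homeomorphic to $(J\times I,J\times0)$. The covering homotopy argument for bundles therefore extends $\tilde g$ to a thickening over all of $D^k\times I$.

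A local homeomorphism which is injective on a compact set is injective on a neighbourhood of that set. Hence there is a neighbourhood $N'$ of $Y\cup L$ in $N$ on which all the $\tilde g_{x,t}$ are defined and all the $\tilde g_{x,1}$ are injective. Compose with a smooth embedding $N\to N'$ which is the identity near $Y\cup L$. We obtain a family of immersions of $N$ which satisfies (i) and (ii) and restricts to $g$. The proof of theorem 1 deforms this to a smooth family. The restriction of the deformation to $L$ is locally flat, by definition, and it preserves (i) and (ii).\qed

\textbf{Proof of theorem 3}

We argue as Krannich and Kupers \cite{KrK} do in higher dimensions. Suppress $N$ and $M$ from the notation and consider the diagram
\[
\begin{array}{ccccc}
\Emb&\longrightarrow&T_k\Emb&\longrightarrow&T_k\Imm\\
\downarrow&&\downarrow&&\downarrow\\
\Embt&\longrightarrow&T_k\Embt&\longrightarrow&T_k\Immt.
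\end{array}
\]
Each $U\in\OO_k$ is the open enlargement of a handlebody with only 0-handles, so theorem 1 applies to it. Thus the right-hand square is a homotopy limit of homotopy cartesian squares, and is itself homotopy cartesian.

By immersion theory $\Imm$ and $\Immt$ are equivalent to spaces of sections. Such functors agree with their $k$th Taylor approximations for $k\ge1$, see \cite{We}. So the outer rectangle is equivalent to the square of theorem 1, and it follows that the left-hand square is homotopy cartesian.

The space $\Gamma(P)$ is connected, because $P$ has only handles of index at most 1 and $\Top(4)/O(4)$ is simply connected. Hence the right-hand vertical map is onto on components, and therefore so is the middle one. It follows that every homotopy fibre of $\Embt\to T_k\Embt$ is equivalent to a homotopy fibre of $\Emb\to T_k\Emb$. The latter map is $k$-connected by (\ref{conv}).\qed

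\section{Proof of theorem 4}

In section 2 the thinness of $P$ entered only through the invariance lemma. We need an equivariant replacement, which we prove by the method of \cite{RS}: each step takes place in a single isotropy type, with the map linear in the normal directions, and is copied to the other points of the orbit. A subscript $G$ denotes equivariant embeddings.

\begin{theorem}
Let $P$ be as in theorem 4. Give $N$ any smooth structure which is standard near $Y$ and for which $G$ acts smoothly, and write $Q_r$ for $N_r$ with this structure. Then $\Emb_G(P,Q_r)\to\Emb_G(P,Q_s)$ is a weak equivalence whenever $0<r<s$.
\end{theorem}

\begin{proof}
Let $Y\times I=P_0\subset P_1\subset\dots\subset P_l=P$ be the stages of the handle decomposition. We prove the statement with source $P_i$ by induction on $i$. For $i=0$ both spaces are contractible. Restriction from $P_{i+1}$ to $P_i$ is a fibration, by equivariant isotopy extension. So it suffices to compare the fibres, for $Q_r$ and for $Q_s$, over an embedding $f\colon P_i\to Q_r$.

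Let $R'\subset R$ be the complements of $f(P_i-\partial_1P_i)$ in $Q_r\subset Q_s$. The compact set $f(P_i)$ lies in $N_{r'}$ for some $r'<r$. Sliding down the collar above height $r'$ shows that $R'\subset R$ is an equivariant topological isotopy equivalence, fixed near the boundary. The fibres in question are the spaces of equivariant embeddings in $R'$ and in $R$ of the next handle $G\times_H(C\times D(W))$, where $C=D^j\times D^{m-j}$, which extend the given attaching map.

Let $R_H$ be the submanifold of points with isotropy group exactly $H$. The quotient $\Pi$ of the normaliser of $H$ by $H$ acts freely on $R_H$. By the uniqueness of equivariant tubular neighbourhoods, an embedding of the handle in $R$ is determined up to contractible choice by the following data, each prescribed on the attaching region:
\begin{itemize}
\item[(a)] an embedding of $C$ in an $m$-dimensional component of $R_H/\Pi$;
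\item[(b)] a lift of this embedding to $R_H$;
\item[(c)] an $H$-linear identification with $C\times W$ of the normal bundle of $R_H$ along the lift.
\end{itemize}
Indeed (a) says that the translates of the lift under $\Pi$ are disjoint. Its other translates lie in points with different isotropy groups, so sufficiently thin normal tubes about all the translates are disjoint.

Forgetting (b) and (c) is a fibration. Its fibre over an embedding in $R'_H/\Pi$ is the same whether we work in $R'$ or in $R$. We are therefore reduced to showing that the topological isotopy equivalence $R'_H/\Pi\subset R_H/\Pi$ induces a weak equivalence on the spaces of smooth embeddings (a).

If $m=4$ then $j\le1$, and this is the first case of the invariance lemma. If $m\le3$ then the spaces of smooth and of topological embeddings of codimension zero are weakly equivalent. This follows from smoothing theory \cite{BL,KS} and the equivalence $O(m)\simeq\Top(m)$, which for $m=3$ is Hatcher's theorem \cite{Ha}. A topological isotopy equivalence induces a homotopy equivalence on spaces of topological embeddings, and the induction is complete.
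\end{proof}

Theorem 4 now follows by repeating section 2. An equivariant family of topological immersions induces a smoothing for which $G$ acts smoothly. Average all the vector fields over $G$, so that the trivialisations $h$ and the flow are equivariant, and take the shrinking isotopy $c_s$ to be equivariant. With theorem 5 in place of the invariance lemma, the proofs of the compression and straightening lemmas then give an equivariant family $\beta$. The deformation (\ref{defo}) is therefore equivariant.\qed

\end{document}
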